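\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Examples}[Theorem]{Examples}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title{Peripheral structures of graphical small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all relatively hyperbolic structures on a group defined by a $Gr'(\frac16)$-labelled graph with finite components, with no bound on the lengths of pieces. Such a group is hyperbolic relative to a finite family of subgroups if and only if the family is almost malnormal, is quasiconvex, and contains conjugates of certain finitely generated subgroups read off from the graph. Infinite components are allowed when they lie near peripheral cosets. We also extend from $Gr'(\frac16)$ to $Gr(7)$ a theorem of S.~Han on graphs with bounded pieces. Finally, we show that high powers of the Fibonacci words define $C'(\frac16)$ groups which have non-trivial Floyd boundary, for the scaling function $(1+n)^{-2}$, and are not relatively hyperbolic. This answers a question of A.~Olshanskii, D.~Osin and M.~Sapir.
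\end{abstract}

\maketitle

\section{Introduction}

Relatively hyperbolic groups go back to Gromov \cite{G87}. They can be recognized from their Cayley graphs: by a theorem of Dru\c{t}u, Osin and Sapir \cite{DS05}, a finitely generated group is hyperbolic relative to subgroups $H_1,\dots,H_m$ exactly when its Cayley graph is asymptotically tree-graded with respect to their left cosets (see Section \ref{sub:rh}). We call a group \emph{properly} relatively hyperbolic if the $H_i$ can be taken to be proper subgroups.

This paper is concerned with the groups of graphical small cancellation theory \cite{G03,dG15}. Let $\Gamma$ be a graph, possibly infinite and disconnected, labelled by a finite set $S$. The group $G(\Gamma)$ has generators $S$, and its relators are the labels of the simple cycles of $\Gamma$. A \emph{piece} is a word which can be read at two essentially different places of $\Gamma$. The metric condition $Gr'(\frac16)$, and the weaker combinatorial condition $Gr(7)$, require pieces to be small compared with cycles (see Section \ref{sub:gsc}). Under either condition the components of $\Gamma$ embed in the Cayley graph $X=\mathscr G(G(\Gamma),S)$, and their images are the \emph{embedded components}.

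Gruber and Sisto \cite{GS18} proved that $X$ becomes hyperbolic when the embedded components are coned off, and gave examples which are not properly relatively hyperbolic. Han then proved the following.

\begin{Theorem}[{\cite[Theorem 1.3]{H20}}]\label{thm:Han}
If $\Gamma$ is $Gr'(\frac16)$-labelled, then $X$ is asymptotically tree-graded with respect to the embedded components exactly when the lengths of the pieces of $\Gamma$ are bounded.
\end{Theorem}

Han also raised the question of which $Gr'(\frac16)$ groups are relatively hyperbolic. Theorem \ref{thm:Han} tests one candidate for the peripheral structure. When the components are finite, a bound on the pieces forces the group to be hyperbolic. So Theorem \ref{thm:Han} leaves the question open for every infinitely presented group of this kind, including the classical $C'(\frac16)$ groups. Our goal is to allow arbitrary pieces and arbitrary peripheral subgroups.

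Let $\cH=\{H_1,\dots,H_m\}$, $m\ge0$, be a family of subgroups of $G(\Gamma)$. It is \emph{almost malnormal} if $H_i\cap gH_jg^{-1}$ is finite unless $i=j$ and $g\in H_i$. It is \emph{quasiconvex} if, for each $i$, all geodesics of $X$ with endpoints in $H_i$ stay within a fixed distance of $H_i$. A collection of subsets of $X$ is \emph{uniformly peripheral} if there is $D$ such that each member has diameter at most $D$ or lies in the $D$-neighborhood of a coset $gH_i$.

\begin{Definition}[return subgroups]
A \emph{geodesic circle} of a graph is an isometrically embedded simple cycle. For $N\ge1$, consider the words read, in either direction, along the geodesic circles of $\Gamma$ of length greater than $2N$. Those of length $N$ are the vertices of a finite graph $\Theta_N$. Each such word $s_0\cdots s_N$ of length $N+1$ is an edge from $s_0\cdots s_{N-1}$ to $s_1\cdots s_N$, labelled $s_0$. For a vertex $u$, the labels of the closed paths at $u$, with edges crossed in either direction, form a finitely generated subgroup $K_u$ of $G(\Gamma)$. These are the \emph{return subgroups of level $N$}.
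\end{Definition}

Our main result is the following characterization.

\begin{Theorem}\label{thm:main}
Let $\Gamma$ be a $Gr'(\frac16)$-labelled graph and let $\cH$ be a finite family of subgroups of $G(\Gamma)$. If $\Gamma$ has infinite components, assume that the infinite embedded components are uniformly peripheral. Then the following are equivalent.
\begin{enumerate}[\rm(i)]
\item $G(\Gamma)$ is hyperbolic relative to $\cH$.
\item $\cH$ is almost malnormal and quasiconvex, and the geodesic circles of the embedded components are uniformly peripheral.
\item $\cH$ is almost malnormal and quasiconvex, and for some $N$ every return subgroup of level $N$ is conjugate into a member of $\cH$.
\end{enumerate}
\end{Theorem}

Every finitely generated group is defined by a $Gr'(\frac16)$-labelled graph, namely its own Cayley graph, and the assumption on infinite components cannot be dropped (Examples \ref{ex}). When all components are finite the assumption is vacuous, and we obtain an answer to Han's question.

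\begin{Corollary}\label{cor:main}
Let $\Gamma$ be a $Gr'(\frac16)$-labelled graph with finite components, for instance the union of the relator cycles of a classical $C'(\frac16)$ presentation. Then $G(\Gamma)$ is properly relatively hyperbolic if and only if, for some $N$, the return subgroups of level $N$ are conjugate into the members of a finite, almost malnormal, quasiconvex family of proper subgroups.
\end{Corollary}

The same method removes the metric hypothesis from Theorem \ref{thm:Han}. The number $7$ below cannot be lowered to $6$ (Examples \ref{ex}).

\begin{Theorem}\label{thm:gr7}
Let $\Gamma$ be a $Gr(7)$-labelled graph. Then $X$ is asymptotically tree-graded with respect to the embedded components if and only if the lengths of the pieces of $\Gamma$ are bounded. In that case the embedded components form finitely many orbits, and $G(\Gamma)$ is hyperbolic relative to the stabilizers of the infinite ones, taken one from each orbit.
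\end{Theorem}

We apply Corollary \ref{cor:main} to the Floyd boundary \cite{F80}. Following \cite[Section 4.5]{OOS09}, give each edge $e$ of a Cayley graph the length $(1+d(1,e))^{-2}$. The \emph{Floyd boundary} is the set of points added by the metric completion, and it is \emph{non-trivial} if it has more than two points. Gerasimov \cite{Ge12} proved that it is non-trivial for non-elementary properly relatively hyperbolic groups. Olshanskii, Osin and Sapir \cite[Problem 7.11]{OOS09} asked whether the converse holds; see also \cite{Y14,DM14}. Levcovitz \cite{L20} showed that no thick group is a counterexample. We answer the question in the negative.

\begin{Theorem}\label{thm:floyd}
Let $w_0=a$, $w_1=ab$, $w_{n+1}=w_nw_{n-1}$ be the Fibonacci words. There is a constant $p_*$ such that, for every infinite set $I\subseteq\{2,3,\dots\}$ and all integers $p_n\ge p_*$, the presentation
\[\langle a,b\mid w_n^{p_n},\ n\in I\rangle\]
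satisfies $C'(\frac16)$ and defines a group which has infinite Floyd boundary and is not properly relatively hyperbolic.
\end{Theorem}

Floyd boundaries are also defined with other scaling functions, such as exponential ones. We make no claim about functions which decay faster than $(1+n)^{-2}$.

For finite $\Gamma$, Theorem \ref{thm:main} is a case of Bowditch's theorem that a hyperbolic group is hyperbolic relative to any almost malnormal quasiconvex family \cite[Theorem 7.11]{B12}. For finite graphs satisfying the analogue of $Gr(7)$ over a free product, hyperbolicity relative to the factors is due to Gruber \cite[Theorem 2.9]{dG15T}. The use of long undistorted cycles as an obstruction to relative hyperbolicity follows the last section of \cite{GS18}. The minimal choice of diagram in the proof of Theorem \ref{thm:gr7} also comes from that paper. The graphs $\Theta_N$ are the Rauzy graphs of symbolic dynamics. The fact that the return words of the Fibonacci word generate the free group, which we check directly, is known \cite{B+15}.

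\vspace{.5em}
\noindent\textbf{Outline of the proof.}
We verify Osin's linear relative isoperimetric inequality. It is enough to fill every relative loop with $n$ letters by a diagram with $O(n)$ faces, each lying near a coset. Euler's formula bounds the number of faces of non-zero curvature. The flat faces form strips, one or two faces thick, between two sides of the diagram; strips of this kind appear in \cite{S90,ACGH19}. Malnormality bounds the number of such faces for each pair of sides, and planarity leaves only $O(n)$ pairs. This proves Theorem \ref{thm:main} when every component lies near one coset. In general we cut the components along the cosets, and check that the new graph is still $Gr'(\frac16)$-labelled.

For Theorem \ref{thm:floyd}, we turn a path in $X$ into a chain of reduced words, in which crossing a relator costs nothing. The golden rotation provides functions on reduced words which vary by $O(1/n)$ at depth $n$. Using them in an induction on the length of the chain, we bound its cost from below.

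\vspace{.5em}
\noindent\textbf{The structure of this paper.}
Section \ref{sec:pre} collects what we need about small cancellation, polygons and relative hyperbolicity. Theorems \ref{thm:main} and \ref{thm:gr7} are proved in Section \ref{sec:proof}, which ends with two examples. Section \ref{sec:floyd} proves Theorem \ref{thm:floyd}.

\section{Preliminaries}\label{sec:pre}

The set $S$ is always finite. We write $G=G(\Gamma)$, denote by $d$ the word metric on $X$, and put $|x|=d(1,x)$. The set of vertices at distance at most $r$ from $Y$ is $N_r(Y)$. A subgraph is said to lie in $N_r(Y)$ if its vertices do. A path $\alpha$ has length $|\alpha|$ and runs from $\alpha_-$ to $\alpha_+$.

\subsection{Graphical small cancellation}\label{sub:gsc}

All labellings are \emph{reduced}: paths without backtracking have freely reduced labels. Maps between labelled graphs preserve labels.

\begin{Definition}[\cite{dG15,GS18}]
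A \emph{piece} is a freely reduced word labelling two paths of $\Gamma$ which are not related by an automorphism of $\Gamma$. A path whose label is a piece is also called a piece. The graph $\Gamma$ is \emph{$Gr(p)$-labelled} if every closed path which is a concatenation of fewer than $p$ pieces is null-homotopic in $\Gamma$. It is \emph{$Gr'(\frac16)$-labelled} if $|\alpha|<\frac16|\mathcal O|$ whenever a piece $\alpha$ is a subpath of a simple cycle $\mathcal O$.
\end{Definition}

The condition $Gr'(\frac16)$ implies $Gr(7)$, which we assume from now on.

\begin{Lemma}[{\cite[Lemma 4.1]{dG15}, \cite[Lemma 2.15]{GS18}}]
Every map from a component of $\Gamma$ to $X$ is injective. If $\Gamma$ is $Gr'(\frac16)$-labelled, such a map is an isometric embedding with convex image.
\end{Lemma}

The images are the embedded components, and $\cA$ denotes the set of all of them. An isomorphism between components of $\Gamma$ extends to an automorphism of $\Gamma$. Hence a reduced path in $X$ is a piece if and only if it lies in two different members of $\cA$. In particular, a simple cycle of $X$ lies in at most one member of $\cA$, and pieces are simple paths in $X$. If $\Gamma$ is $Gr'(\frac16)$-labelled, a non-empty intersection of two members of $\cA$ is therefore a convex tree, so \emph{every piece is a geodesic of $X$}.

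A \emph{diagram} is a finite contractible planar $2$-complex in which every face is bounded by a simple cycle. Its boundary and the boundaries of its faces are oriented counterclockwise. A \emph{reduced diagram} is a labelled diagram with a map of its $1$-skeleton to $X$, such that the boundary of each face $\Pi$ maps isomorphically to a simple cycle of some $A(\Pi)\in\cA$, and $A(\Pi)\ne A(\Pi')$ whenever two faces $\Pi,\Pi'$ share an edge. Distances between vertices of a diagram are always measured between their images in $X$.

\begin{Lemma}[{\cite[Lemma 2.13]{dG15}, \cite[Section 2]{GS18}}]\label{lem:vK}
Every closed path in $X$ is the image of the boundary path of a reduced diagram.
\end{Lemma}

For classical presentations we also use Greendlinger's lemma. Here cyclic shifts and inverses of relators count as relators.

\begin{Lemma}[{\cite[Theorem V.4.5]{LS77}}]\label{lem:Green}
Let $W$ be a non-empty cyclically reduced word which is trivial in a group with a $C'(\frac16)$ presentation. Then either $W$ is a relator, or the cyclic word $W$ contains disjoint subwords with \emph{weights} in $\{1,2,3\}$, of total weight at least $6$, such that a subword of weight $k$ forms more than $\frac{2+k}{6}$ of a relator.
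\end{Lemma}

\subsection{Combinatorial polygons}

An \emph{$n$-gon} is a diagram $\Delta$ whose boundary path is divided into non-trivial subpaths $\gamma_1,\dots,\gamma_n$, called \emph{sides}. Their endpoints are the \emph{corners}, and we require every vertex of valence $1$ to be a corner. The \emph{nodes} are the corners and the vertices of valence at least $3$. They cut the $1$-skeleton into \emph{arcs}.

Divide the complement of $\Delta$ in the sphere into $n$ \emph{sectors}, the $j$-th lying along $\gamma_j$. An arc has two \emph{banks}, each of which is a face or a sector. The arc is \emph{interior}, \emph{exterior} or a \emph{bridge} according as two, one or none of its banks are faces. For a face $\Pi$, let $i(\Pi)$ and $e(\Pi)$ be the numbers of its interior and exterior arcs. Let $c(\Pi)$ be the number of its angles at nodes which are bounded by exterior arcs on both sides. Put
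\[\kappa(\Pi)=i(\Pi)+2e(\Pi)+c(\Pi)-6.\]
The next lemma is a variant of the curvature formulas of \cite{LS77,S90}.

\begin{Lemma}\label{lem:euler}
If an $n$-gon has $E$ arcs and $F$ faces, then $E\le 3F+2n$ and $\sum_\Pi\kappa(\Pi)\le3n$.
\end{Lemma}

\begin{proof}
Let $V$ be the number of nodes. The first inequality follows from $V-E+F=1$ and $2E\ge3V-2n$.

For a node $v$, let $b(v)$ be the number of ends of bridges at $v$, and let $c(v)$ be the number of angles at $v$ counted by the $c(\Pi)$. We have
\[2E=\sum_v\deg v=\sum_\Pi\bigl(i(\Pi)+2e(\Pi)\bigr)+\sum_v b(v),\]
so Euler's formula reads
\[\sum_\Pi\kappa(\Pi)+\sum_v\bigl(2\deg v+b(v)-c(v)-6\bigr)=-6.\]
An end of an exterior arc bounds only one angle of a face, so $2c(v)\le\deg v$. Hence the term of $v$ is non-negative if $\deg v\ge4$. The same holds if $\deg v=3$, because then $c(v)=1$ forces the third arc at $v$ to be a bridge. The remaining nodes are corners. Their terms are at least $-3$, since an arc ending at a vertex of valence $1$ is a bridge.
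\end{proof}

\subsection{Relative hyperbolicity and tree-graded spaces}\label{sub:rh}

Given $\cH=\{H_1,\dots,H_m\}$, put $\widetilde G=F(S)*H_1*\dots*H_m$. A \emph{relative word} is a word in the alphabet $S^{\pm1}\sqcup\bigsqcup_i(H_i\setminus\{1\})$.

\begin{Definition}[\cite{O06}]
The group $G$ is \emph{hyperbolic relative to $\cH$} if there are a finite subset $R$ of the kernel of $\widetilde G\to G$ and a constant $C$ such that every relative word of length $n$ which is trivial in $G$ equals in $\widetilde G$ a product of at most $Cn$ conjugates of elements of $R^{\pm1}$. The least number of conjugates needed is the \emph{area} of the word.
\end{Definition}

Put $H_0=\{1\}$ and let $\cP$ be the collection of cosets $gH_i$, $0\le i\le m$. Cosets with different indices are regarded as different. A collection of subsets is uniformly peripheral exactly when, for some $D$, each member lies in $N_D(P)$ for some $P\in\cP$.

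The space $X$ is \emph{asymptotically tree-graded} with respect to a collection $\mathcal B$ if the following holds in each of its asymptotic cones: two different limits of sequences from $\mathcal B$ share at most one point, and every non-trivial simple geodesic triangle lies in such a limit. See \cite{DS05,D09} for details. We use the following facts.

\begin{Lemma}\label{lem:DS}
\begin{enumerate}[\rm(a)]
\item \textup{\cite[Theorem 1.11 and Appendix]{DS05}, \cite[Proposition 2.36]{O06}.} If $G$ is hyperbolic relative to $\cH$, then $X$ is asymptotically tree-graded with respect to $\cP$, and $\cH$ is almost malnormal.
\item \textup{\cite[Theorem 4.1 and Lemma 4.15]{DS05}.} Let $X$ be asymptotically tree-graded with respect to $\mathcal B$. Then intersections of different members of $\mathcal B$ have uniformly bounded diameter. There is $D_0$ such that a geodesic $\alpha$ with endpoints within $\frac13|\alpha|$ of $B\in\mathcal B$ meets $N_{D_0}(B)$. There is $D_1$ such that a geodesic with endpoints in $N_{D_0}(B)$ lies in $N_{D_1}(B)$.
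\end{enumerate}
\end{Lemma}

The following observation is standard.

\begin{Lemma}\label{lem:mal}
If $\cH$ is almost malnormal, then for each $r$ there is $M(r)\ge2r$ such that $\diam(N_r(P)\cap N_r(Q))\le M(r)$ for all $P\ne Q$ in $\cP$.
\end{Lemma}

\begin{proof}
Only finitely many cosets meet $N_r(1)$. So the map $x\mapsto(x^{-1}P,x^{-1}Q)$ takes finitely many values on $N_r(P)\cap N_r(Q)$. Its fibers are orbits of the finite group $\Stab(P)\cap\Stab(Q)$, so the intersection is finite. Up to translation, it is non-empty for only finitely many pairs $(P,Q)$.
\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:gr7}}\label{sec:proof}

\subsection{Polygons with few faces}

Let $w=t_1\cdots t_n$ be a relative word which is trivial in $G$, and let $x_j=t_1\cdots t_j\in G$. Put $P_j=x_{j-1}H_i$ if $t_j$ is a letter from $H_i$, and $P_j=x_{j-1}H_0$ if $t_j\in S^{\pm1}$. Call $w$ \emph{admissible} if it is non-empty, none of its letters is trivial in $G$, and the cosets $P_j$ of the letters from the $H_i$ are pairwise different.

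\begin{Proposition}\label{prop:fill}
Suppose there are constants $D,M,K\ge1$ with the following property. For each admissible word $w$ there is an $n$-gon $\Delta$, with a map of its $1$-skeleton to $X$ sending $\gamma_j$ to a path from $x_{j-1}$ to $x_j$, and there is a coset $P(\Pi)\in\cP$ for each face $\Pi$, such that, when the $j$-th sector is given the coset $P_j$:
\begin{enumerate}[\rm(1)]
\item each arc lies in $N_D(P)$ for the coset $P$ of either of its banks;
\item if the banks of an arc $\alpha$ have different cosets, then $d(\alpha_-,\alpha_+)\le M$;
\item $\Delta$ has at most $Kn$ faces.
\end{enumerate}
Then $G$ is hyperbolic relative to $\cH$.
\end{Proposition}

\begin{proof}
Let $R$ be the finite set of relative words of length at most $4D+2$ which are trivial in $G$ and whose letters $t$ all satisfy $|t|\le M+2D$.

For $P=gH_i$ and $x\in N_D(P)$, choose a word $u_{x,P}$ in $S^{\pm1}$ of length at most $D$ with $xu_{x,P}\in P$. Take it empty if $x\in P$. For $x,y\in N_D(P)$ put
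\[\langle x,y\rangle_P=u_{x,P}\,h\,u_{y,P}^{-1}\in\widetilde G,\qquad\text{where } h=(xu_{x,P})^{-1}(yu_{y,P})\in H_i.\]
This element maps to $x^{-1}y$, and $\langle x,y\rangle_P\langle y,z\rangle_P=\langle x,z\rangle_P$ in $\widetilde G$. If $x,y$ also lie in $N_D(Q)$ and $d(x,y)\le M$, then $\langle x,y\rangle_P\langle x,y\rangle_Q^{-1}\in R$.

Let $w$ be admissible. Relabel each arc $\alpha$ of $\Delta$ by $\langle\alpha_-,\alpha_+\rangle_P$, where $P$ is the coset of a chosen bank. By (2), passing to the other bank changes the label by at most one element of $R$. The product of the $\langle\alpha_-,\alpha_+\rangle_{P(\Pi)}$ around a face $\Pi$ is trivial in $\widetilde G$. So the area of the new label of $\partial\Pi$ is at most its number of arcs. Likewise, the new label of $\gamma_j$ can be changed to $\langle x_{j-1},x_j\rangle_{P_j}$ using one relator per arc. This last element equals $t_j$ if $t_j$ comes from some $H_i$, and otherwise differs from $t_j$ by an element of $R$. The boundary label of $\Delta$ is a product of conjugates of face labels, one for each face. By Lemma \ref{lem:euler}, the area of $w$ is at most $2E+n\le(6K+5)n$.

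The same bound follows for all $w$ by induction on $n$. A letter which is trivial in $G$ belongs to $R$ and can be deleted at cost $1$. Suppose $w=w'hw''h'w'''$, where $h,h'\in H_i$ have the same coset. Then $w''$ represents some $k\in H_i$, and $w$ is the product of a conjugate of $w''k^{-1}$ and of $w'(hkh')w'''$. These two relative words are trivial in $G$ and shorter than $w$, and their total length is at most $n$.
\end{proof}

\subsection{Counting flat faces}

\begin{Proposition}\label{prop:count}
Let $\Gamma$ be $Gr'(\frac16)$-labelled and let $\cH$ be almost malnormal and quasiconvex. If $\cA$ is uniformly peripheral, then $G$ is hyperbolic relative to $\cH$.
\end{Proposition}

\begin{proof}
Given an admissible word, join $x_{j-1}$ to $x_j$ by a geodesic $\gamma_j$, and fill the resulting loop by a reduced diagram $\Delta$. It is an $n$-gon, since geodesics do not backtrack. By the hypotheses there is $D\ge1$, independent of the word, such that $\gamma_j\subseteq N_D(P_j)$ for each $j$, and each face $\Pi$ has a coset $P(\Pi)$ with $\partial\Pi\subseteq N_D(P(\Pi))$. Conditions (1) and (2) of Proposition \ref{prop:fill} hold with $M=M(D)$. It remains to count faces.

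Every arc is a geodesic of $X$. An exterior arc of $\Pi$ thus has length at most $\frac12|\partial\Pi|$. An interior arc of $\Pi$ is a piece, and has length less than $\frac16|\partial\Pi|$.

\medskip\noindent\textbf{Step 1. The flat faces.}
If $e(\Pi)=0$ then $i(\Pi)\ge7$, and if $e(\Pi)=1$ then $i(\Pi)\ge4$. Each exterior arc is followed by an interior arc or by an angle counted by $c(\Pi)$. So $i(\Pi)+c(\Pi)\ge e(\Pi)$, and $\kappa(\Pi)\ge3e(\Pi)-6$. Hence $\kappa(\Pi)\ge0$ for all faces. A face with $\kappa(\Pi)=0$ is called \emph{flat}, and is of one of two types.
\begin{itemize}
\item[I.] $\partial\Pi=\alpha\rho_1\rho_2\rho_3\rho_4$, with $\alpha$ exterior and the $\rho_l$ interior. Here $|\alpha|>\frac13|\partial\Pi|$ and $|\rho_2|+|\rho_3|>\frac16|\partial\Pi|$.
\item[II.] $\partial\Pi=\alpha\rho\alpha'\rho'$, with $\alpha,\alpha'$ exterior and each of $\rho,\rho'$ an interior arc or a point. Here $|\alpha|,|\alpha'|>\frac16|\partial\Pi|$.
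\end{itemize}
A non-flat face has at most $\kappa(\Pi)+6\le7\kappa(\Pi)$ arcs. By Lemma \ref{lem:euler} there are at most $3n$ non-flat faces, and at most $21n$ faces share an arc with one of them. Call the remaining faces \emph{regular}.

\medskip\noindent\textbf{Step 2. Flat faces join different sides.}
The exterior arcs of a face of type II lie on different sides. Indeed, if $\alpha$ preceded $\alpha'$ on one side, we would have $|\alpha|+|\alpha'|\le d(\alpha_-,\alpha'_+)\le|\rho'|$, which is false.

Next let $\partial\Pi=\alpha\rho_1\cdots\rho_4$ and $\partial\Pi'=\alpha'\rho'_1\cdots\rho'_4$ be of type I, with $\alpha$ preceding $\alpha'$ on one side. We claim that if $\rho_l$ is the reverse of $\rho'_{l'}$, then $l=1$ and $l'=4$. By reflection it is enough to exclude $l\ge2$.

If $l\ge2$ and $l'\le3$, then the path $\rho'_1\cdots\rho'_{l'-1}\rho_{l+1}\cdots\rho_4$ joins $\alpha'_+$ to $\alpha_-$. Its length is at most $\frac13|\partial\Pi'|+\frac13|\partial\Pi|<|\alpha'|+|\alpha|$, contrary to the side being geodesic. If $l\ge2$ and $l'=4$, then $\rho_l$ starts at $\alpha'_-$, so
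\[|\alpha|+d(\alpha_+,\alpha'_-)=d(\alpha_-,\alpha'_-)\le|\rho_l\cdots\rho_4|.\]
For $l\ge3$ the right side is less than $\frac13|\partial\Pi|<|\alpha|$. For $l=2$ the right side is less than $\frac12|\partial\Pi|$, while the left side is $|\alpha|+|\rho_1|$, the length of the rest of $\partial\Pi$. Both are impossible, and the claim follows.

In particular, suppose $\Pi$ is of type I with exterior arc on $\gamma_j$. Then a flat face adjacent to $\Pi$ along $\rho_2$ or $\rho_3$ has an exterior arc on a side other than $\gamma_j$.

\medskip\noindent\textbf{Step 3. Counting regular faces.}
Put $r=D+3M$. A flat face $\Pi$ with an exterior arc $\alpha$ on $\gamma_j$ satisfies $\partial\Pi\subseteq N_r(P_j)$. This is clear if $P(\Pi)=P_j$. Otherwise $|\alpha|\le M$, and so $|\partial\Pi|<6M$. For $j\ne k$ put $Y_{jk}=N_r(P_j)\cap N_r(P_k)$. Either $P_j\ne P_k$ or both are points, so $\diam Y_{jk}\le M':=M(r)$.

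Assign each flat face to one side on which it has an exterior arc. Consider the dual graph of the decomposition of the sphere into faces and sectors. Delete the non-flat faces, and contract each flat face along one edge into the sector of its side. After discarding loops and repeated edges we get a planar graph $\Xi$ on $\{1,\dots,n\}$. It has at most $3n$ edges.

Let $\Pi$ be a regular face assigned to $\gamma_j$. We claim that $j$ has a neighbor $k$ in $\Xi$ such that $Y_{jk}$ contains an arc of $\Pi$ of length greater than $\frac1{12}|\partial\Pi|$. If $\Pi$ is of type II, let $\gamma_k$ be the side containing its other exterior arc. Then $\partial\Pi\subseteq Y_{jk}$. If $\Pi$ is of type I, take the longer of $\rho_2,\rho_3$, and let $\Pi'$ be the flat face across it. If $\Pi'$ is assigned to a side other than $\gamma_j$, let $\gamma_k$ be that side. Otherwise $\Pi'$ is of type II by Step 2, and we let $\gamma_k$ be its other side. In both cases $k$ is a neighbor of $j$, and $\partial\Pi\cap\partial\Pi'\subseteq Y_{jk}$.

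Since arcs are geodesics, the claim gives $|\partial\Pi|<12M'$. Thus $\Pi$ has an edge on $\gamma_j$ lying in $N_{6M'}(Y_{jk})$. The geodesic $\gamma_j$ has at most $13M'$ such edges, and each belongs to at most one face. There are at most $6n$ ordered pairs of neighbors $(j,k)$. Hence $\Delta$ has at most $(24+78M')n$ faces, and Proposition \ref{prop:fill} applies.
\end{proof}

\subsection{Cutting the components}

Under the hypotheses of Theorem \ref{thm:main}, different geodesic circles of one finite component may lie near different cosets. We deal with this by changing the defining graph.

\begin{Lemma}\label{lem:cut}
Let $\Gamma$ be $Gr'(\frac16)$-labelled and let $\cH$ be almost malnormal. Suppose that the infinite members of $\cA$ and the geodesic circles of the members of $\cA$ are uniformly peripheral. Then there is a $Gr'(\frac16)$-labelled graph $\Gamma'$, defining the same quotient $G$ of $F(S)$, whose embedded components are uniformly peripheral.
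\end{Lemma}

\begin{proof}
Choose an integer $D$ such that each of these sets lies in some $N_D(P)$, and an integer $M\ge M(D)$. Call $A\in\cA$ \emph{large} if it is finite and has no simple cycle of length at most $6M+6$. The simple cycles of $X$ of length at most $6M+6$ form finitely many orbits, and each lies in at most one member of $\cA$. So the finite members of $\cA$ which are not large have bounded diameter.

For $A$ large and $P\in\cP$, let $A_P$ be the union of the geodesic circles of $A$ which lie in $N_D(P)$. Let $\cA'$ consist of the connected components of all the graphs $A_P$, together with the members of $\cA$ which are not large. This collection is $G$-invariant and uniformly peripheral. Let $\Gamma'$ be the disjoint union of one member from each $G$-orbit in $\cA'$.

The labels of closed paths of $\Gamma'$ are trivial in $G$. Conversely, a reduced closed path in a graph which is not a geodesic circle splits into two shorter closed paths, at a repeated vertex or along a shortcut. So the relators coming from a large $A$ are consequences of the labels of its geodesic circles. Each of these circles lies in a member of $\cA'$. Hence $G(\Gamma')=G$, and the images of the components of $\Gamma'$ in $X$ are exactly the members of $\cA'$.

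Let $\alpha$ be a piece of $\Gamma'$ in a simple cycle $\mathcal O$ of some $B\in\cA'$. The label of $\alpha$ has a second, essentially different, occurrence in $\Gamma'$. Translating it onto $\alpha$ gives $B'\in\cA'$ containing $\alpha$. We have $B'\ne B$, since otherwise a translation would induce an automorphism of $\Gamma'$ relating the two occurrences.

If $B,B'$ come from different members of $\cA$, then $\alpha$ is a piece of $\Gamma$, and $|\alpha|<\frac16|\mathcal O|$. Otherwise they are components of $A_P$ and $A_Q$, with $A$ large and $P\ne Q$. Then the vertex set of $\alpha$ has diameter at most $M$. Reduced paths of length $M+1$ in $A$ are geodesics of $A$, hence of $X$. So $|\alpha|\le M<\frac16|\mathcal O|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(ii)$\Rightarrow$(i). Apply Proposition \ref{prop:count} to the graph given by Lemma \ref{lem:cut}.

(i)$\Rightarrow$(ii). By Lemma \ref{lem:DS}, $\cH$ is almost malnormal and quasiconvex. Suppose that for each $n$ some geodesic circle $C_n$ of an embedded component lies in no $N_n(P)$. Then $|C_n|\to\infty$, and each $C_n$ is isometrically embedded in $X$. Form an asymptotic cone with an ultrafilter $\omega$, observation points on $C_n$ and scaling constants $|C_n|$. The limit of the $C_n$ is an isometrically embedded circle, hence a simple geodesic triangle. So it lies in $\lim_\omega P_n$ for some $P_n\in\cP$.

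Cut $C_n$ into six subpaths whose lengths differ by at most $1$. Their endpoints are at distance $o(|C_n|)$ from $P_n$ along $\omega$. By Lemma \ref{lem:DS}(b), $\omega$-almost surely each of them has a vertex in $N_{D_0}(P_n)$. These six vertices cut $C_n$ into paths of length at most $\frac12|C_n|$, which are geodesics. So $C_n\subseteq N_{D_1}(P_n)$, a contradiction.

(ii)$\Rightarrow$(iii). Choose $D$ such that each of the circles lies in some $N_D(P)$, and take $N>M(D)$. Let $u$ be a vertex of $\Theta_N$. The path from $1$ labelled $u$ is a geodesic of length $N$ contained in one of the circles. So it lies in $N_D(P(u))$ for a unique $P(u)\in\cP$, and $P(u)$ is not a point since $N>2D$. Let $s_0\cdots s_N$ be an edge from $u$ to $u'$. The path from $1$ with this label also lies in some $N_D(P)$, and uniqueness gives $P(u)=P=s_0P(u')$. Therefore $K_u$ stabilizes $P(u)$, and so is conjugate into a member of $\cH$.

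(iii)$\Rightarrow$(ii). In each component of $\Theta_N$ fix a vertex $u$, and fix $g_u$ and $i$ with $K_u\le g_uH_ig_u^{-1}$. For each vertex $v$ of that component, let $c_v$ be the label of a path from $u$ to $v$. Consider a geodesic circle of an embedded component, of length greater than $2N$, with consecutive vertices $y_0,y_1,\dots$. The words $v_j$ of length $N$ read from $y_j$ are the vertices of a path in $\Theta_N$ with the same label as the circle. Thus $c_{v_0}y_0^{-1}y_jc_{v_j}^{-1}\in K_u$ for the appropriate $u$. So $y_j$ lies within $|g_u|+|c_{v_j}|$ of the coset $y_0c_{v_0}^{-1}g_uH_i$. This bound is uniform because $\Theta_N$ is finite. The remaining circles have diameter at most $N$.
\end{proof}

\subsection{The $Gr(7)$ condition}

\begin{proof}[Proof of Theorem \ref{thm:gr7}]
A piece is a simple path in the intersection of two members of $\cA$, and $X$ has bounded valence. So the ``only if'' part follows from Lemma \ref{lem:DS}(b).

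Assume now that all pieces have length at most $M$, where $M\ge1$ is an integer. A reduced path of length $M+1$ lies in at most one member of $\cA$. A member of $\cA$ through $1$ which contains no such path starting at $1$ lies in $N_M(1)$. Hence only finitely many members of $\cA$ contain $1$. It follows that $\cA$ has finitely many orbits, and that each $A\in\cA$ has finitely many vertices modulo $\Stab(A)$.

Choose representatives $A_1,\dots,A_m$, containing $1$, of the orbits of infinite members, and let $H_i=\Stab(A_i)$. Put $P(gA_i)=gH_i$. For finite $A$, let $P(A)$ be a coset of $H_0$ contained in $A$. There is $D\ge1$ with $P(A)\subseteq A\subseteq N_D(P(A))$ for all $A\in\cA$.

Let $t_1\cdots t_n$ be admissible. If $t_j\in S^{\pm1}$, let $\gamma_j$ be the corresponding edge. Otherwise let $B_j\in\cA$ be the component with $P(B_j)=P_j$, and let $\gamma_j$ be a path in $B_j$ from $x_{j-1}$ to $x_j$. Among all choices of these paths and of a reduced diagram $\Delta$ for $\gamma_1\cdots\gamma_n$, take one in which $\Delta$ has the fewest edges.

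A vertex of valence $1$ which is not a corner could be deleted with its edge, so $\Delta$ is an $n$-gon. Suppose a face $\Pi$ had an edge on $\gamma_j$ and $A(\Pi)=B_j$. We could then delete that edge and the interior of $\Pi$, and lead $\gamma_j$ around the rest of $\partial\Pi$. This contradicts minimality.

So every arc of a face is a piece, except possibly those which form a side with $t_j\in S^{\pm1}$. All but at most $n$ faces therefore have at least $7$ arcs. Lemma \ref{lem:euler} gives $7(F-n)\le2E\le6F+4n$, that is, $F\le11n$. Give each face $\Pi$ the coset $P(A(\Pi))$. An arc whose banks have different cosets is a single edge or lies in two different members of $\cA$, so its endpoints are at distance at most $M$. By Proposition \ref{prop:fill}, $G$ is hyperbolic relative to $\{H_1,\dots,H_m\}$.

By Lemma \ref{lem:DS}(a), $X$ is asymptotically tree-graded with respect to $\cP$. In any asymptotic cone, $\cP$ and $\cA$ have the same limit sets apart from single points. So $X$ is asymptotically tree-graded with respect to $\cA$.
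\end{proof}

\begin{Examples}\label{ex}
\textbf{1.} Let $\Gamma$ be the standard Cayley graph of $\mathbb Z^2$. It has no pieces. A geodesic circle which crosses a line of the dual grid does so in two antipodal edges, so it cannot cross two parallel such lines. Hence the only geodesic circles are the unit squares. The empty family satisfies (ii) and (iii) of Theorem \ref{thm:main}, but not (i).

\smallskip\noindent\textbf{2.} Let $\Gamma$ be a hexagon labelled $abca^{-1}b^{-1}c^{-1}$. Its pieces have length at most $1$, so it is $Gr(6)$-labelled. The relator is the commutator of $ab$ and $cb$, so $G(\Gamma)\cong\mathbb Z^2*\mathbb Z$. This group is not hyperbolic. Its Cayley graph is therefore not asymptotically tree-graded with respect to the hexagons.
\end{Examples}

\section{The proof of Theorem \ref{thm:floyd}}\label{sec:floyd}

\subsection{Fibonacci words}

Put $q_n=|w_n|$. We have $w_n=\phi^n(a)$, where $\phi$ is the automorphism $a\mapsto ab$, $b\mapsto a$ of $F(a,b)$. So $\{w_n,w_{n+1}\}$ is a basis of $F(a,b)$. Let $T$ be the Cayley tree of $F(a,b)$. Until Section \ref{sub:end}, distances and segments $[g,g']$ refer to $T$. An \emph{axis} is a line $L\subseteq T$ labelled $\cdots w_nw_nw_n\cdots$ for some $n\ge2$, and we write $q(L)=q_n$.

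\begin{Lemma}\label{lem:overlap}
Two different axes $L,L'$ share fewer than $4\min\{q(L),q(L')\}$ edges.
\end{Lemma}

\begin{proof}
The words $w_n$ are positive, so the two axes orient their common segment in the same way. If $q(L)=q(L')$, a common segment of length $q(L)$ would force $L=L'$.

Let $q(L)=q_n<q_k=q(L')$. By the Fine--Wilf theorem \cite{FW65}, a word of length at least $q_n+q_k$ with periods $q_n$ and $q_k$ has period $\gcd(q_n,q_k)$. Since $w_k$ is not conjugate to a proper power, the common segment is shorter than $2q_k$. Its label is therefore a subword of $w_k^3$. Now $w_2^3$ is a subword of $w_6$, so $w_k^3$ is a subword of $w_{k+4}$. No Fibonacci word contains a non-empty fourth power \cite{K83}. The label has period $q_n$, so its length is less than $4q_n$.
\end{proof}

\begin{Proposition}\label{prop:nrh}
If $I\subseteq\{2,3,\dots\}$ is infinite and all $p_n\ge24$, then $\langle a,b\mid w_n^{p_n},\ n\in I\rangle$ satisfies $C'(\frac16)$, and the group $G$ it defines is not properly relatively hyperbolic.
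\end{Proposition}

\begin{proof}
The first statement follows from Lemma \ref{lem:overlap}. Given $N$, choose $k$ with $q_k\ge N$, and let $u$ be the prefix of $w_k$ of length $N$. The words $w_ku$ and $w_{k+1}u$ begin and end with $u$. They are subwords of $w_{k+3}=w_{k+1}w_kw_{k+1}$, hence of all sufficiently long relators. So $w_k$ and $w_{k+1}$ label closed paths at $u$ in $\Theta_N$, and $K_u=G$. Now apply Corollary \ref{cor:main}.
\end{proof}

\subsection{Slowly varying functions on the tree}

The construction below uses the classical coding of the golden rotation by Fibonacci words. It is modelled on nearest point projection in the $\mathbb R$-tree associated with a system of partial isometries (see \cite{CHL09}), but we need no results about such trees.

Let $\tau=\frac{1+\sqrt5}2$, and let $\theta\colon F(a,b)\to\mathbb R$ be the homomorphism with $\theta(a)=\tau^{-2}$ and $\theta(b)=\tau^{-2}-1$. By induction, $\theta(w_n)=(-1)^n\tau^{-n-2}$ and $\tau^n\le q_n\le\tau^{n+1}$. Therefore
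\begin{equation}\label{eq:theta}
\frac1{3q_n}\le|\theta(w_n)|\le\frac1{q_n}.
\end{equation}
The \emph{width} $\wid(u)$ of a reduced word $u$ is the diameter of the set of values of $\theta$ on the prefixes of $u$, including the empty word and $u$ itself. It is invariant under inversion and does not increase on passing to subwords. Also $\wid(w_n^k)=\wid(w_n)+(k-1)|\theta(w_n)|$ for $k\ge1$.

\begin{Lemma}\label{lem:width}
We have $\wid(w_n)<1$ for all $n$, and $\wid(u)\ge1-\frac6{1+|u|}$ for every reduced word $u$.
\end{Lemma}

\begin{proof}
By induction, each prefix of $w_n$ is a product of distinct words $w_k$ with $k\le n$. So $\wid(w_n)<\sum_{k\ge0}\tau^{-k-2}=1$.

If $u$ has letters of both signs, then $\theta$ takes the value $\pm1$ on a subword of length $2$, and $\wid(u)\ge1$. So assume that $u$ is positive. Modulo $1$, the values of $\theta$ on its prefixes are $k\theta(a)$, $0\le k\le|u|$. Choose $q=q_n$ with $\frac12(1+|u|)\le q\le1+|u|$, and let $r$ be the number of letters $b$ in $w_n$. Then $\gcd(q,r)=1$ since $w_n$ belongs to a basis, and $|q\theta(a)-r|\le1/q$ by \eqref{eq:theta}. Thus $|k\theta(a)-kr/q|<1/q$ for $0\le k<q$. So these values leave no gap in $\mathbb R/\mathbb Z$ longer than $3/q$, and $1-\wid(u)\le3/q$.
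\end{proof}

Let $\operatorname{cl}\colon\mathbb R\to[0,1]$ be the nearest point map. For a letter $s$ define $f_s\colon[0,1]\to[0,1]$ by $f_s(t)=\operatorname{cl}(t-\theta(s))$. For a reduced word $u=s_1\cdots s_k$ put
\begin{gather*}
f_u=f_{s_1}\circ\dots\circ f_{s_k},\qquad J(u)=f_u([0,1]),\\
\dom(u)=\{t\in\mathbb R: t+\theta(v)\in[0,1]\text{ for all prefixes }v\text{ of }u\}.
\end{gather*}
The maps $f_u$ are non-decreasing and $1$-Lipschitz, and $J(u)\subseteq J(v)$ if $v$ is a prefix of $u$. The following two facts hold by induction on $|u|$.
\begin{itemize}
\item[$(J_1)$] If $\wid(u)\le1$, then $J(u)=\dom(u)$, an interval of length $1-\wid(u)$. Otherwise $J(u)$ is a point.
\item[$(J_2)$] If $\eta\ge0$ and $t+\theta(v)\in[-\eta,1+\eta]$ for all prefixes $v$ of $u$, then $J(u)$ meets $[t-\eta,t+\eta]$.
\end{itemize}
Indeed, $J(su)=\operatorname{cl}(J(u)-\theta(s))$ and $\dom(su)=[0,1]\cap(\dom(u)-\theta(s))$. For $(J_1)$, note that $\operatorname{cl}$ sends a closed interval to its intersection with $[0,1]$ if this is non-empty, and to a point otherwise. For $(J_2)$, note that $[t-\eta,t+\eta]$ meets $[0,1]$, so $\operatorname{cl}$ maps it into itself.

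For vertices $o,g$ of $T$ define $h_o(g)=\min J(u)$, where $u$ is the label of $[o,g]$. Call a vertex of an axis \emph{marked} if the two rays of the axis from it are labelled $w_nw_n\cdots$ and $w_n^{-1}w_n^{-1}\cdots$.

\begin{Lemma}\label{lem:h}
Let $L$ be an axis and let $q=q(L)$.
\begin{enumerate}[\rm(a)]
\item If $[o,g]$ and $[o,g']$ share $k$ edges, then $|h_o(g)-h_o(g')|\le\frac6{1+k}$.
\item If each of them has at least $q$ edges in $L$, then $|h_o(g)-h_o(g')|\le\frac{20}{d(o,L)+q}$.
\item If $o$ is a marked vertex of $L$, and $[o,g]$ and $[o,g']$ follow $L$ in opposite directions for at least $20q$ edges, then $|h_o(g)-h_o(g')|\ge\frac1{3q}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By $(J_1)$ and Lemma \ref{lem:width}, $J(u)$ has length at most $6/(1+|u|)$. This gives (a).

(b) The two labels begin with $uv$ and $uv'$, where $u$ labels the segment from $o$ to $L$, and $v,v'$ label segments of $L$ of length $q$. Suppose $v\ne v'$. Then $v'^{-1}v$ is a subword of $w_n^{\pm3}$, where $q=q_n$, so its width is at most $1+2/q$. Hence a single $t$ satisfies the hypothesis of $(J_2)$, with $\eta=1/q$, for both $v$ and $v'$. The intervals $J(v),J(v')$ have length at most $6/q$, so their union has diameter at most $14/q$. This bound also holds if $v=v'$. Applying $f_u$, and using (a), we get
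\[|h_o(g)-h_o(g')|\le\min\Bigl\{\frac{14}q,\frac6{1+|u|}\Bigr\}\le\frac{20}{|u|+q}.\]

(c) Let $w$ be the one of $w_n^{\pm1}$ with $\delta:=\theta(w)>0$, and let $\xi$ be the left endpoint of $\dom(w)=J(w)$. Then $\xi\le f_w(\xi)\le f_w(\xi+\delta)=\xi$. So $\xi\in J(w^{20})$. Since $\wid(w^{20})\ge1-\frac6q+\frac{19}{3q}>1$, we get $J(w^{20})=\{\xi\}$. On the other hand, $J(w^{-1})=\dom(w^{-1})=\dom(w)+\delta$. So the two values differ by at least $\delta$, and \eqref{eq:theta} applies.
\end{proof}

\subsection{Chains}

Fix an integer $\nu$ with $\sum_{j=1}^\nu\frac1j\ge10^5$, and put
\[\mu=100(\nu+1),\qquad\varepsilon=\frac1{\mu+1},\qquad p_*=7\mu.\]
For an axis $L$, let $e_L$ be its vertex closest to $1$, and let $t_L(g)$ be the number of edges of $[1,g]\cap L$. Put
\[\sigma(L)=|e_L|+q(L),\qquad U(L)=\{g: t_L(g)\ge5q(L)\}.\]
Note that $e_L\in[1,g]$ for all $g\in U(L)$. Let $\pi_L$ be the nearest point projection to $L$.

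\begin{Lemma}\label{lem:shadow}
If $L'\ne L$ and $e_L\in[1,e_{L'}]$, then $\diam\pi_L(U(L'))<4q(L)$.
\end{Lemma}

\begin{proof}
For $g\in U(L')$, the vertex $\pi_L(g)$ is the last vertex of $[1,g]$ on $L$. If $e_{L'}\notin L$, it equals $\pi_L(e_{L'})$. Suppose $e_{L'}\in L$. From $e_{L'}$ the segment $[1,g]$ follows $L'$ for at least $5q(L')$ edges. By Lemma \ref{lem:overlap} it leaves $L$ while doing so. Hence $\pi_L(g)\in L\cap L'$.
\end{proof}

A \emph{chain} is a finite sequence $g_0,\dots,g_k$ of vertices of $T$, and its \emph{steps} are the pairs of consecutive terms. The \emph{branch point} of a step $(g,g')$ is the last common vertex $z$ of $[1,g]$ and $[1,g']$. The step is a \emph{jump along $L$} if both $[z,g]$ and $[z,g']$ begin with $\mu q(L)$ edges of the axis $L$. In that case $z=e_L$ and $g,g'\in U(L)$. A jump has \emph{cost} $0$, and any other step has cost $1/(1+|z|)$. The cost of a chain is the sum of the costs of its steps.

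A chain $g_0,\dots,g_k$ \emph{leaves} $L$ if $t_L(g_0)\ge\mu q(L)$, $g_k\notin U(L)$, and $e_L\in[1,g_i]$ for all $i$.

\begin{Proposition}\label{prop:chain}
A chain which leaves $L$ has cost at least $\varepsilon/\sigma(L)$.
\end{Proposition}

\begin{proof}
Take a counterexample $g_0,\dots,g_k$ with $k$ minimal over all axes $L$. Write $q=q(L)$ and $t_i=t_L(g_i)$, so that $t_i=d(e_L,\pi_L(g_i))$. By minimality, $t_i<\mu q$ for $i>0$, and $t_i\ge5q$ for $i<k$.

\medskip\noindent\textbf{Step 1. The projection to $L$ moves slowly.}
A step which is not a jump costs less than $\varepsilon/\sigma(L)$. So its branch point $z$ satisfies
\begin{equation}\label{eq:deep}
|z|>|e_L|+\mu q.
\end{equation}
For $i>0$, the segment $[1,g_i]$ leaves $L$ at a vertex of norm less than $|e_L|+\mu q$. So the two terms of such a step have the same projection to $L$.

For a jump along $L'$ we have $L'\ne L$, because $t_i<\mu q$ for $i>0$. Also $e_L\in[1,e_{L'}]$, since $e_{L'}$ is the branch point. By Lemma \ref{lem:shadow}, the projection moves by less than $4q$.

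It follows that all the $\pi_L(g_i)$ lie on one ray of $L$ from $e_L$. For $1\le j\le\nu$, choose a marked vertex $o_j$ on this ray, at distance $\lambda_j\in[100jq,100jq+q)$ from $e_L$. Let $b_j$ be the first index $i$ with $t_i\le\lambda_j-30q$. Let $a_j$ be the last index $i<b_j$ with $t_i\ge\lambda_j+30q$. Let $C_j$ be the subchain $g_{a_j},\dots,g_{b_j}$. On $C_j$ we have $|t_i-\lambda_j|<34q$. So the $C_j$ are pairwise disjoint, and each has fewer than $k$ steps. We will prove that
\begin{equation}\label{eq:Cj}
\cost(C_j)\ge\frac{\varepsilon}{720|o_j|}.
\end{equation}
Since $|o_j|\le101j\sigma(L)$ and $720\cdot101<10^5$, summing over $j$ then shows that the chain costs at least $\varepsilon/\sigma(L)$, a contradiction. Fix $j$ and write $o=o_j$.

\medskip\noindent\textbf{Step 2. Covering $C_j$ by blocks.}
We associate to each step of $C_j$ a subchain $B$ of $C_j$, called a \emph{block}, and a number $\sigma_B$. If the step is not a jump, then $B$ is the step itself, and $\sigma_B=1+|z|$ for its branch point $z$. If it is a jump along $L'$, then $B$ is the longest subchain of $C_j$ which contains the step and has all its terms in $U(L')$, and $\sigma_B=\sigma(L')$. Let $B^+$ be $B$ extended by one step at each end, where this is possible within $C_j$. We claim that if $B$ is maximal under inclusion among blocks, then
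\begin{equation}\label{eq:block}
\cost(B^+)\ge\varepsilon/\sigma_B.
\end{equation}

This is clear unless $B$ comes from a jump along some $L'$. In that case $B\ne C_j$ by Lemma \ref{lem:shadow}. So $B^+$ has a step between an end term $g\in U(L')$ of $B$ and a term $g'\notin U(L')$. Let $z$ be its branch point.

Suppose $e_{L'}\in[1,g']$. Then the part of $B^+$ from the jump to $g'$, reversed if necessary, leaves $L'$. It has fewer than $k$ steps, so \eqref{eq:block} holds by the minimality of $k$.

Otherwise $|z|<|e_{L'}|$. If $(g,g')$ is not a jump, then it costs at least $1/\sigma(L')$ and we are done. Suppose it is a jump along $L''$. Then $e_{L''}=z$, so $L''\ne L'$. The segment $[1,g]$ contains $\mu q(L'')$ edges of $L''$ starting at $z$, and $5q(L')$ edges of $L'$ starting at the later vertex $e_{L'}$. By Lemma \ref{lem:overlap}, fewer than $4q(L'')$ of the former edges come after $e_{L'}$. Hence $e_{L'}\in U(L'')$, and so $U(L')\subseteq U(L'')$. The block of $(g,g')$ then properly contains $B$, which is excluded. This proves \eqref{eq:block}.

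\medskip\noindent\textbf{Step 3. The variation of $h_o$.}
Choose a minimal family of maximal blocks covering the steps of $C_j$. Each step lies in at most two of these blocks $B$, hence in at most six of the $B^+$. If one of them has $\sigma_B\le2|o|$, then \eqref{eq:block} gives \eqref{eq:Cj}. So assume that $\sigma_B>2|o|$ for all of them.

We claim that the values of $h_o$ on such a block $B$ differ by at most $20/(\sigma_B-|o|)$. Suppose $B$ comes from a step $(g,g')$ which is not a jump. Then $|z|>|o|$ by \eqref{eq:deep}. So $[o,g]$ and $[o,g']$ both contain $[o,z]$, and Lemma \ref{lem:h}(a) applies. Suppose $B$ comes from a jump along $L'$. Since $|e_{L'}|\ge|e_L|$, we have $[1,o]\cap L'\subseteq L\cap L'$, which has fewer than $4q(L')$ edges. So $[o,g]$ has at least $q(L')$ edges in $L'$ for every $g\in U(L')$. As $d(o,L')\ge|e_{L'}|-|o|$, Lemma \ref{lem:h}(b) gives the claim.

Combining the claim with Lemma \ref{lem:h}(c) and \eqref{eq:block}, we obtain
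\[\frac1{3q}\le|h_o(g_{a_j})-h_o(g_{b_j})|\le\sum_B\frac{40}{\sigma_B}\le\frac{40}\varepsilon\sum_B\cost(B^+)\le\frac{240}{\varepsilon}\cost(C_j).\]
Since $q\le|o|$, this gives \eqref{eq:Cj}.
\end{proof}

\subsection{From paths to chains}\label{sub:end}

Let $G=\langle a,b\mid w_n^{p_n},\ n\in I\rangle$ with all $p_n\ge p_*$, and let $X$ be its Cayley graph. We regard geodesic words for elements of $G$ as vertices of $T$.

\begin{Lemma}\label{lem:step}
Let $g,g'$ be geodesic words for $x,y\in G$, where $x\ne1$ and $d(x,y)\le|x|/100$. Then the step $(g,g')$ costs at most $2/|x|$.
\end{Lemma}

\begin{proof}
Let $z$ be the branch point. We assume $|z|\le|x|/2$ and show that the step is a jump. Let $\gamma,\gamma'$ be the geodesics of $X$ from $1$ labelled $g,g'$. Choose vertices $x'\in\gamma$ and $y'\in\gamma'$ maximizing
\[\Phi=|x'|+|y'|-4d(x',y').\]
Comparing with $(x,y)$ gives $d(x',y')\le d(x,y)$ and $|x'|,|y'|\ge0.95|x|$. Let $u$ and $u'$ be the labels of $\gamma$ and $\gamma'$ from $z$ to $x'$ and $y'$. Let $v$ label a geodesic from $x'$ to $y'$. Then $|u|,|u'|\ge45|v|$.

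If $v$ is empty, then $u,u'$ have equal length and different first letters, and we delete their longest common suffix. If $v$ is not empty, a cancellation at $x'$ or $y'$ would allow us to increase $\Phi$. In either case $W=uvu'^{-1}$ is non-empty, cyclically reduced, and trivial in $G$. The cyclic word $W$ consists of geodesic words meeting at the \emph{junctions} $z,x',y'$, of which the last two coincide if $v$ is empty.

We claim that there are a relator $r$ and a subword $s$ of the cyclic word $W$, forming more than $\frac23$ of $r$, which consists of $u_1'^{-1}u_1$ and possibly some letters of $v$. Here $u_1,u_1'$ are non-empty prefixes of $u,u'$. If $W$ is a relator, take all of $W$. Otherwise consider the subwords given by Lemma \ref{lem:Green}. There are at least two of them. None is geodesic, so each has a junction in its interior.

If one of weight at least $2$ has $z$ in its interior, it misses one of the other junctions, and we take it as $s$. If not, then since the total weight is at least $6$, the junctions $x'$ and $y'$ lie in the interiors of different subwords. One of these has weight $3$ and has no other junction in its interior. By symmetry suppose it is $u_2v_2$, where $u_2$ is a suffix of $u$ and $v_2$ is a prefix of $v$. There is a relator $r=u_2v_2t$ with $|t|<\frac16|r|$. We have $|u_2|\le\frac12|r|$, so $|v_2|>\frac13|r|$. Moving $x'$ back along $u_2$ decreases $|x'|$ by at most $\frac12|r|$, and decreases $d(x',y')$ by more than $\frac16|r|$. This increases $\Phi$, a contradiction. The claim follows.

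Each of $u_1,u_1'$ has length at most $\frac12|r|$. If $s$ contains letters of $v$, then it contains all of $u$ or of $u'^{-1}$, so $|v|\le\frac1{90}|r|$. In all cases
\[|u_1|,|u_1'|>\Bigl(\frac23-\frac12-\frac1{90}\Bigr)|r|>\frac17|r|.\]
Now $r$ is a cyclic shift of some $w_n^{\pm p_n}$, and $\frac17|r|\ge\mu q_n$. The segment of $T$ through $z$ labelled $u_1'^{-1}u_1$ thus lies on an axis, and $(g,g')$ is a jump along it.
\end{proof}

\begin{Lemma}\label{lem:rays}
For all $n\ge2$ and $k\ge0$, the word $u=w_n^\mu b^k$ is geodesic in $G$.
\end{Lemma}

\begin{proof}
No relator contains $b^2$. With Lemma \ref{lem:overlap}, this shows that a common subword of $u$ and a cyclic shift of $w_l^{\pm p_l}$ has length at most $\mu q_l+1$. This is less than a third of that relator.

Suppose that $u'\ne u$ is a geodesic word for the same element. Deleting the longest common prefix, and then the longest common suffix, leaves words $u_0,u_0'$. Here $u_0$ is non-empty and positive, and $W=u_0u_0'^{-1}$ is cyclically reduced. If $W$ is a relator, then $u_0$ forms at least half of it. Otherwise each subword given by Lemma \ref{lem:Green} has in its interior one of the at most two junctions of $W$. So there are two such subwords, both of weight $3$, each containing one junction. At most half of a relator fits in $u_0'$, so more than a third of one lies in $u_0$. Both cases are impossible.
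\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:floyd}]
By Proposition \ref{prop:nrh}, it remains to show that the Floyd boundary is infinite. By Lemma \ref{lem:rays}, for $n\ge2$ the word $w_n^\mu bbb\cdots$ labels a geodesic ray from $1$. This ray has finite Floyd length and converges to a boundary point $\xi_n$. We show that $\xi_n\ne\xi_l$ for $n\ne l$.

Let $\beta$ be a path in $X$ from $x=w_n^\mu b^k$ to $y=w_l^\mu b^k$, of Floyd length $\ell$. If $\beta$ has a vertex of norm less than $200$, then $\ell\ge200^{-2}$. Suppose it has none. Put $x_0=x$, and let $x_{i+1}$ be the vertex $\lfloor|x_i|/100\rfloor$ edges after $x_i$ on $\beta$, or the endpoint $y$ if fewer edges remain. Stop at the end of $\beta$. Except for the last one, the subpath from $x_i$ to $x_{i+1}$ has at least $|x_i|/200$ edges, each of Floyd length at least $(2|x_i|)^{-2}$. So its Floyd length is at least $1/(800|x_i|)$.

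Choose geodesic words for the $x_i$, using $w_n^\mu b^k$ and $w_l^\mu b^k$ at the two ends. By Lemma \ref{lem:step}, they form a chain of cost at most $1600\ell+4/|y|$. Let $L$ be the axis through $1$ which contains the positive powers of $w_n$. Then $e_L=1$, and the chain leaves $L$ by Lemma \ref{lem:overlap}. Proposition \ref{prop:chain} gives
\[1600\ell+\frac4{|y|}\ge\frac\varepsilon{q_n}.\]
Letting $k\to\infty$, we find that the Floyd distance between $\xi_n$ and $\xi_l$ is at least $\min\{200^{-2},\varepsilon/(1600q_n)\}>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGH19} G. N. Arzhantseva, C. H. Cashen, D. Gruber and D. Hume, \emph{Negative curvature in graphical small cancellation groups}, Groups Geom. Dyn. 13 (2019).

\bibitem{B+15} V. Berth\'e, C. De Felice, F. Dolce, J. Leroy, D. Perrin, C. Reutenauer and G. Rindone, \emph{Acyclic, connected and tree sets}, Monatsh. Math. 176 (2015).

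\bibitem{B12} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem{CHL09} T. Coulbois, A. Hilion and M. Lustig, \emph{$\mathbb R$-trees, dual laminations and compact systems of partial isometries}, Math. Proc. Cambridge Philos. Soc. 147 (2009).

\bibitem{DM14} S. Das and M. Mj, \emph{Controlled Floyd separation and non relatively hyperbolic groups}, arXiv:1408.0879.

\bibitem{D09} C. Dru\c{t}u, \emph{Relatively hyperbolic groups: geometry and quasi-isometric invariance}, Comment. Math. Helv. 84 (2009).

\bibitem{DS05} C. Dru\c{t}u and M. Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, with an appendix by D. Osin and M. Sapir, Topology 44 (2005).

\bibitem{FW65} N. J. Fine and H. S. Wilf, \emph{Uniqueness theorems for periodic functions}, Proc. Amer. Math. Soc. 16 (1965).

\bibitem{F80} W. J. Floyd, \emph{Group completions and limit sets of Kleinian groups}, Invent. Math. 57 (1980).

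\bibitem{Ge12} V. Gerasimov, \emph{Floyd maps for relatively hyperbolic groups}, Geom. Funct. Anal. 22 (2012).

\bibitem{G87} M. Gromov, \emph{Hyperbolic groups}, in Essays in group theory, Springer, 1987.

\bibitem{G03} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).

\bibitem{dG15} D. Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{dG15T} D. Gruber, \emph{Infinitely presented graphical small cancellation groups}, Ph.D. thesis, University of Vienna, 2015.

\bibitem{GS18} D. Gruber and A. Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier 68 (2018).

\bibitem{H20} S. Han, \emph{Relative hyperbolicity of graphical small cancellation groups}, arXiv:2010.13528.

\bibitem{K83} J. Karhum\"aki, \emph{On cube-free $\omega$-words generated by binary morphisms}, Discrete Appl. Math. 5 (1983).

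\bibitem{L20} I. Levcovitz, \emph{Thick groups have trivial Floyd boundary}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem{LS77} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{OOS09} A. Yu. Olshanskii, D. V. Osin and M. V. Sapir, \emph{Lacunary hyperbolic groups}, with an appendix by M. Kapovich and B. Kleiner, Geom. Topol. 13 (2009).

\bibitem{O06} D. V. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

\bibitem{S90} R. Strebel, \emph{Small cancellation groups}, appendix to Sur les groupes hyperboliques d'apr\`es Mikhael Gromov, Birkh\"auser, 1990.

\bibitem{Y14} W. Yang, \emph{Peripheral structures of relatively hyperbolic groups}, J. Reine Angew. Math. 689 (2014).

\end{thebibliography}

\end{document}
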